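\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}
\title[A Cylinder Driven through a Maxwellian Gas]{Drift, Diffusion and the Einstein Relation for a Body Driven through a Maxwellian Gas of Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cylinder of finite mass slides along its axis under a constant force and collides elastically with the particles of an infinite ideal gas, initially in Gibbs equilibrium. All recollisions are kept and no parameter is scaled. In three or more dimensions, for every mass, density and force, we prove that the cylinder has a deterministic drift velocity and that its fluctuations converge to a nondegenerate Brownian motion. The mobility and the diffusion constant satisfy the Einstein relation.
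\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A body pulled through a gas by a constant force is expected to acquire a mean velocity and to diffuse around its mean motion. For a weak force, the ratio of mean velocity to force should be determined by the diffusion constant at zero force. This is the Einstein relation. Our problem is to derive these three statements from Newton's laws when the only randomness lies in the initial state of the gas. The obstacle is that a particle can strike the body many times, at widely separated moments. Moreover the force keeps the system out of equilibrium, so there is no known invariant probability measure from which to draw estimates.

Most rigorous work on a body in a gas lets some parameter tend to a limit in which recollisions disappear; see \cite{DGL,BGS,BL} and the surveys \cite{Spohn,SzT}. At fixed parameters, the closest results are those of Boldrighini and Soloveitchik. They considered a rod in the plane that moves along a line, and they proved the existence of drift and diffusion \cite{BS1} and the Einstein relation \cite{BS2}. However, the transverse velocities in their gas are bounded away from zero. Every particle then leaves the track of the rod after a bounded time, and the system is exponentially ergodic. This hypothesis excludes the Maxwellian distribution. A related model, with particles that start at rest and have artificial lifetimes, is treated in \cite{PSV}. To our knowledge the problem has remained open for a gas in true thermal equilibrium. In the present paper we solve it for a cylinder in dimension $d\ge3$.

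The slow particles that were removed in \cite{BS1,BS2} are well understood when the gas is a continuum. In that setting the motion is deterministic, and these particles cause an algebraic approach to the terminal velocity \cite{CMP,ACMP,CS}. We take our main idea from Chen and Strauss \cite{CS}, who developed it from \cite{CMP}. Suppose that a particle has consecutive collisions at times $s<t$ with a cylinder of radius $r$ and velocity $V$. Then its velocity in between satisfies the \emph{precollision conditions}
\begin{equation}\label{pre}
v_x=\frac1{t-s}\int_s^tV(t')\,dt',\qquad |v_\perp|\le\frac{2r}{t-s}.
\end{equation}
Thus a bound on the time averages of $V$ confines the whole memory of the gas to a small set of trajectories. In \cite{CS} this gives a bound on the force. For a gas of discrete particles in dimension $d\ge3$, we show that the set has \emph{finite measure}. It is therefore empty with positive probability, and when it is empty the system starts afresh.

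The precise model is as follows. The body is a right circular cylinder in $\mathbb R^d$ of mass $M>0$, which can move only along its axis. Its position is $X(t)$, with $X(0)=0$, and its velocity is $V(t)$. Between collisions $M\,dV/dt=E$, where $E$ is a constant. The particles have unit mass and do not interact with each other. Initially they form a Poisson process of density $\rho>0$ outside the body, with independent standard gaussian velocities, so that the temperature is 1. The initial velocity $V(0)$ is independent of the gas and has an arbitrary probability density. Reflection on the lateral side is specular. At either end of the cylinder $v_\perp$ is unchanged, while $V$ and $v=v_x$ become
\begin{equation}\label{coll}
V'=V+\frac{2}{M+1}(v-V),\qquad v'=v+\frac{2M}{M+1}(V-v).
\end{equation}

\begin{theorem}\label{ThDrift}
Let $d\ge3$, $M>0$, $\rho>0$ and $E\in\mathbb R$. There are numbers $u(E)$ and $\sigma(E)>0$, independent of the law of $V(0)$, such that $X(t)/t\to u(E)$ almost surely. As $\lambda\to\infty$, the process
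\[
\frac{X(\lambda t)-u(E)\lambda t}{\sigma(E)\sqrt\lambda},\qquad t\ge0,
\]
converges in law, in the topology of locally uniform convergence, to a standard Brownian motion.
\end{theorem}

\begin{theorem}\label{ThEinstein}
The functions $u$ and $\sigma$ are continuous, $u(E)$ has the sign of $E$, and
\[
\lim_{E\to0}\frac{u(E)}{E}=\frac{\sigma(0)^2}{2}.
\]
\end{theorem}

The limit $t\to\infty$ is taken here before the limit $E\to0$. Both theorems hold under Assumptions A1--A3 of Section 2, which also allow a planar gas whose transverse velocity density vanishes linearly at zero. We do not treat the Maxwellian gas in the plane, where the set mentioned above has infinite measure. Nor do we treat a body that is free to move in all directions.

In Section 2 we reduce the model to one on the line in which each particle has a lifetime. We also record a consequence of time reversal, which is a form of the identity of Bochkov and Kuzovlev \cite{BK}. Section 3 bounds the speed of the body. A fast body must give to the particles more momentum than energy conservation permits.

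Section 4 constructs times at which the system is renewed. It combines \eqref{pre} with the splitting device of Nummelin \cite{Num}. Similar uses of empty cones occur for random walks in dynamic environments \cite{HHSST}. When $d=3$, the bound that we obtain on the time between renewals just fails to give a finite variance. Section 5 overcomes this by showing that a particle with a very long lifetime hardly disturbs the body. In Section 6 we prove the two theorems. The use of the time scale $E^{-2}$ in the Einstein relation comes from \cite{LR}, and its combination with renewal times from \cite{GMP}.

\section{Collisions with the Body}

\subsection{Lifetimes}

The transverse position of a freely moving particle lies in the cross-section of the cylinder during at most one time interval $[\beta,\beta+\tau]$. We say that the particle is \emph{born} at time $\beta$, is \emph{alive} in this interval, and has \emph{lifetime} $\tau$. Collisions with the ends do not change the interval.

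A particle that would be born inside the body is reflected by the lateral side. It exerts no axial force and never returns. We discard such particles, and we shift each particle born to the right of the body by the length of the cylinder. This operation depends only on the past, and the births are uniform along the axis, so it preserves their Poisson law. The body is now a point on a line.

A particle is described by its \emph{mark} $(\beta,\tau,x,v)$, where $t\mapsto x+tv$ is its \emph{free line}, the line that it follows until its first collision. From now on $v$ always denotes this original axial velocity. The marks form a Poisson process with intensity
\[
\mu=d\beta\,\nu(d\tau)\,dx\,g(v)\,dv,\qquad g(v)=(2\pi)^{-1/2}e^{-v^2/2}.
\]
The particle interacts with the body by \eqref{coll} while it is alive, and ignores it at other times. We need only the following properties of $\nu$.

\medskip
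\noindent\textbf{A1.} The measure $\nu$ is finite.

\noindent\textbf{A2.} $\nu((0,h))>0$ for every $h>0$.

\noindent\textbf{A3.} $\nu((t,\infty))\le Ct^{-3}$ for $t\ge1$.
\medskip

Changing the units of time and length by the same factor, we may also assume that $\nu([2,3])>0$. By A3, for $\ell\ge1$,
\begin{equation}\label{tails}
\int_{\tau\ge\ell}(1+\tau)\,\nu(d\tau)\le C\ell^{-2},\qquad
\int_{\tau\ge\ell}(1+\tau)^2\,\nu(d\tau)\le C\ell^{-1}.
\end{equation}

\begin{example}
For the Maxwellian gas, the total mass of $\nu$ is the incoming flux through a unit length of the tube swept by the body. It is finite. Large transverse velocities give A2. As in \eqref{pre}, a lifetime longer than $t$ requires $|v_\perp|\le2r/t$, and the flux of such particles is $O(t^{-d})$. So A3 holds for $d\ge3$.
\end{example}

\begin{example}
Let $d=2$, and let the transverse velocity have an even density $f$ with unbounded support and finite first moment. If $f(w)\le C|w|$ near zero, then A1--A3 hold.
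\end{example}

We fix $E_0$ and assume that $|E|\le E_0$. The positive constants $c,C$ may depend on $M$, $\nu$ and $E_0$, but never on $E$.

\subsection{Existence and Time Reversal}

\begin{lemma}\label{exist}
Almost surely the motion is defined for all $t\ge0$, with finitely many collisions in each bounded interval. For fixed $t$, the position $X(t)$ is continuous in probability as a function of $E$.
\end{lemma}

\begin{proof}
With finitely many particles, the evolution is a piecewise smooth flow that preserves Lebesgue measure. The standard flux argument for billiards \cite[Chapter 6]{CFS} shows that the following occur only for a null set of data: grazing collisions, simultaneous collisions, collisions at a birth or a death, and accumulations of collisions. Outside this set, the motion on $[0,t]$ depends continuously on $E$.

Now keep only the particles whose free lines visit $[-R,R]$ at some time in $[0,t]$ at which they are alive. Almost surely $\sum v^2\le C_tR$ for these particles once $R$ is large. Until the body leaves $[-R,R]$, energy conservation gives $MV^2\le MV(0)^2+2|E|R+C_tR$. Hence for large $R$ it does not leave before time $t$, and the other particles never touch it.
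\end{proof}

\begin{lemma}\label{reversal}
If $V(0)$ is a centered gaussian with variance $1/M$, then for every measurable $f\ge0$,
\begin{equation}\label{rev}
\EE f(-X(t))=\EE\big[e^{-EX(t)}f(X(t))\big].
\end{equation}
\end{lemma}

\begin{proof}
Replace the line by a circle of length $R$, and keep the finitely many particles that are alive at some time in $[0,t]$. Use positions relative to the body, and let $X(t)$ be its total displacement. Consider the map that runs the dynamics for time $t$, reverses all velocities, and reflects the intervals of life by $s\mapsto t-s$. It is an involution. It preserves Lebesgue measure and the law of the intervals, it changes $X(t)$ to $-X(t)$, and it increases the kinetic energy by $EX(t)$. Since the initial density is proportional to the exponential of minus the kinetic energy, \eqref{rev} holds on the circle. By the proof of Lemma \ref{exist}, the law of $X(t)$ converges in total variation as $R\to\infty$. This gives \eqref{rev} for bounded $f$ with compact support, and hence in general.
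\end{proof}

\subsection{Precollisions}

We shall reveal the particles as the body finds them.

\begin{definition}
A \emph{state} at time 0 consists of the velocity $V(0)$, a finite list of \emph{known} living particles with their marks and present positions and velocities, and a set $\cI$ of \emph{inspected} marks, all born before time 0. The remaining, \emph{unknown}, particles form a Poisson process with intensity $\mu$ on the complement of $\cI$. The \emph{load} of the state is
\[
H=V(0)^2+\sum_{\text{known, alive}}(1+v^2).
\]
\end{definition}

We always place the body at the origin in the initial state. Let $\cM_t$ be the set of marks whose free line meets the graph of $X$ at a time in $[0,t]$ at which the mark is alive. An unknown particle collides by time $t$ exactly when its mark lies in $\cM_t$. We then say that it has been \emph{met}. It becomes known, and $\cM_t$ is added to the inspected set.

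At an integer time $k$ we may also inspect a further set of marks, of finite measure and born before $k$, chosen in terms of what is known. The particles found there become known. Such an inspection has no effect on the motion. We write
\[
\Delta_k=\max_{[k,k+1]}X-\min_{[k,k+1]}X,\qquad W_k=\sup_{[k,k+1]}|V|,\qquad S_n=\sum_{k=0}^{n-1}(1+\Delta_k).
\]

\begin{lemma}\label{explore}
(i) Conditionally on all that is known at an integer time, the system is in a state in the sense just defined.

(ii) For every function $\psi\ge0$ of the mark, summing over the initially unknown particles,
\begin{equation}\label{super}
\EE\exp\Big(\sum_{\cM_n}\psi-\int_{\cM_n}(e^\psi-1)\,d\mu\Big)\le1.
\end{equation}
Up to a bounded stopping time, the expected number of particles of a given class that become known is at most the expected measure of the newly inspected marks of that class.

(iii) If $\psi$ depends only on $(\tau,v)$, then
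\begin{equation}\label{window}
\int_{\cM_{k+1}\setminus\cM_k}\psi\,d\mu\le(1+\Delta_k)\iint(1+\tau)(1+|v|)\,\psi\,\nu(d\tau)\,g(v)\,dv.
\end{equation}
\end{lemma}

\begin{proof}
Changing the particles outside the inspected set changes neither the motion so far nor that set. Thus the inspected set is a stopping set. We use two standard facts about a Poisson process and a stopping set; see \cite{Zuyev}. First, given its restriction to the set, the process is Poisson outside it. This gives (i) and the last assertion of (ii). Second, the exponential in \eqref{super}, with the integral restricted to the complement of the initial set $\cI$, is the likelihood ratio on $\cM_n$ for multiplying the intensity by $e^\psi$. Its mean is therefore at most 1.

A mark met during $[k,k+1]$ has $\beta\in[k-\tau,k+1]$. Given $v$, its coordinate $x$ lies in an interval of length $\Delta_k+|v|$. This proves (iii).
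\end{proof}

Suppose that $0\le\phi\le\Gamma(1+v^2)$. Taking $\psi=\phi/4\Gamma$ in \eqref{super} and using $e^\psi-1\le\psi e^\psi$, we obtain
\begin{equation}\label{conc}
\PP\Big(\sum_{\cM_n}\phi\ge\int_{\cM_n}e^{(1+v^2)/4}\phi\,d\mu+4\Gamma y\Big)\le e^{-y}.
\end{equation}

\section{Main Estimates of the Speed}

A particle stays on the same side of the body throughout its life. By \eqref{coll}, every collision increases the velocity of a particle on the right and decreases that of a particle on the left. So the total impulse that a particle receives in a time interval is $|w'-w|$, where $w$ and $w'$ are its velocities at the two ends of the interval. We claim that
\begin{equation}\label{mono}
(w'-w)^2\le2(w'^2-w^2)+4v^2.
\end{equation}
Indeed, on the right we have $w'\ge w\ge-|v|$, and
\[
2(w'^2-w^2)-(w'-w)^2=(w'-w)(w'+3w).
\]
The right side is nonnegative if $w\ge0$, and it is at least $-4w^2$ otherwise. The left is symmetric.

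\begin{lemma}\label{speed}
For every state, every integer $n\ge1$ and every $y\ge n+H$, we have with probability at least $1-Ce^{-cy}$ that
\[
S_n\le\sum_{k<n}(1+W_k)\le Cy,\qquad\max_{k<n}W_k^2\le Cy.
\]
\end{lemma}

\begin{proof}
By \eqref{window} and \eqref{conc}, outside an event of probability $e^{-y}$ the sum of $1+v^2$ over the particles known by time $n$ is at most $C(S_n+y)$. We work outside this event. Energy conservation on $[0,t]$ reads
\[
MV(t)^2+\sum(w'^2-w^2)=MV(0)^2+2EX(t).
\]
Let $I$ be the total impulse given to the particles during $[0,n]$. From \eqref{mono} and $|w'-w|\le1+(w'-w)^2$ we get
\begin{equation}\label{upper}
\max_{k<n}W_k^2\le C_1(S_n+y),\qquad I\le C_1(S_n+y).
\end{equation}

Next we bound $I$ from below. Let $p_k$ and $q_k$ be the integer parts of the minimum and the maximum of $X$ on $[k,k+1]$. Let $B\ge12$ be a constant, and call $k$ \emph{fast} if $k\ge1$ and $q_k-p_k\ge B$. For fast $k$, consider the particles with
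\[
\beta\in[k-1,k),\qquad\tau\in[2,3],\qquad|v|\le1,
\]
whose free lines at time $k$ lie in the middle third of $[p_k,q_k]$. Such a particle is alive throughout $[k,k+1]$, and it remains on one side of the body while the body visits both extremes of its range. Within two time units of its birth it is therefore displaced from its free line by at least $B/3-2$. So it receives an impulse of at least $B/12$. Different values of $k$ give different particles.

Suppose that $s/2<S_n\le s$, where $s\ge C_2y$ and $C_2$ is large depending on $B$. By \eqref{upper}, $\Delta_0\le C\sqrt s$. Hence
\begin{equation}\label{fast}
\sum_{k\text{ fast}}(q_k-p_k)\ge S_n-(B+2)n-\Delta_0\ge s/4.
\end{equation}
For a \emph{fixed} sequence $(p_k,q_k)_{k<n}$ that satisfies \eqref{fast}, the number of particles just described is a Poisson variable with mean at least $c_0s$, where $c_0$ does not depend on $B$. It is less than $c_0s/2$ with probability at most $e^{-c_0s/8}$.

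The increments of the sequence form a vector in $\mathbb Z^{2n}$ whose $\ell^1$ norm is at most $Cs$. For any $\gamma>0$ there are at most $e^{\gamma s+C_\gamma n}$ such vectors. Take $\gamma=c_0/32$, and enlarge $C_2$ so that $C_\gamma n\le\gamma s$. Outside an event of probability $e^{-c_0s/16}$, it follows that $I\ge Bc_0s/24$. If $B$ was chosen larger than $48C_1/c_0$, this contradicts \eqref{upper}.

Summing over dyadic $s$, we conclude that $S_n\le Cy$ with the stated probability. Finally, $W_k$ is at most $\Delta_k$ plus the variation of $V$ on $[k,k+1]$, and the variation of $V$ on $[0,n]$ is at most $(|E|n+I)/M$. The lemma now follows from \eqref{upper}.
\end{proof}

In particular, for states with $H\le1$ there is a constant $C$ such that
\begin{equation}\label{linear}
\sup_n(S_n-Cn)\quad\text{has an exponential tail.}
\end{equation}
The next lemma shows that the load does not build up over long times. Let $H_k$ be the load at time $k$ when no further inspections are made.

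\begin{lemma}\label{load}
Start from a state with $H\le1$, and let $a,t\ge1$. With probability at least $1-Cte^{-c\sqrt a}$, we have $H_k\le a$ and $W_k^2\le Ca$ for all $k\le t$.
\end{lemma}

\begin{proof}
We may assume that $a$ is large. Let $n=\lfloor a/B\rfloor$, where $B$ is a large constant. With the stated probability, the following two properties hold for all $j\le t$. First, by Lemma \ref{speed} applied at time $j$,
\begin{equation}\label{each}
\sum_{i=j}^{j+n-1}W_i\le C_3(n+H_j),\qquad\max_{j\le i<j+n}W_i^2\le C_3(n+H_j).
\end{equation}
Second,
\begin{equation}\label{atoms}
H_j-V(j)^2\le C\max_{i<j}(1+W_i)+\sqrt a.
\end{equation}
For \eqref{atoms} we apply \eqref{conc} to $1+v^2$ times the indicator of being alive at time $j$. A particle met during $[i,i+1]$ and alive at time $j$ has $\tau\ge j-i-1$. So by \eqref{tails} and \eqref{window}, that interval contributes at most $C(1+W_i)(j-i)^{-2}$ to the integral.

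Assume that $H_j\le a$ for all $j<k$. Then $W_j^2\le Ca$ for $j<k$ by \eqref{each}, and so $H_j-V(j)^2\le C\sqrt a$ for $j\le k$. If $k\ge n$, then \eqref{each} at time $k-n$ provides some $j\in[k-n,k)$ with $W_j\le CB$. For this $j$ we have $H_j\le n$. If $k<n$, the same is true of $j=0$. In both cases \eqref{each} at time $j$ gives $V(k)^2\le2C_3n\le a/2$, provided $B\ge4C_3$. Hence $H_k\le a$, and the lemma follows by induction.
\end{proof}

\section{Renewal Scheme}

\subsection{The Cone}

Let $A_*$ be a constant to be fixed below. Let $\cC_k$ be the set of marks that are alive at time $k$ and whose free line satisfies
\[
|x+sv-X(k)|\le A_*(k-s)\quad\text{for some }s\in[\beta,k].
\]
If all the averages of $V$ over intervals ending at $k$ are bounded by $A_*$, this set contains every mark that could have had a precollision. That is how we use \eqref{pre}.

\begin{lemma}\label{cone}
The measure $\mu(\cC_k)$ is a finite constant, and $\mu(\cC_k\cap\{\tau>\ell\})\le C/\ell$ for $\ell\ge1$. Suppose in addition that
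\begin{equation}\label{incone}
|X(k)-X(s)|\le A_*(k-s)\quad\text{for }0\le s\le k.
\end{equation}
Then $\cC_k$ contains every mark of $\cM_k\cup\cC_0\cup\dots\cup\cC_{k-1}$ that is alive at time $k$, and
\begin{equation}\label{increment}
\mu\big((\cC_k\setminus\cC_0)\cap\{\tau>\ell\}\big)\le Ck\ell^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
A mark in $\cC_k$ has $\beta\in[k-\tau,k]$. Given $(\beta,\tau,v)$, the allowed values of $x$ form an interval $J_k$. It is the convex hull of the point $X(k)-kv$ and the interval of radius $A_*(k-\beta)$ centered at $X(k)-\beta v$. Its length is at most $(2A_*+|v|)\tau$. So the first two assertions follow from A1 and \eqref{tails}.

Under \eqref{incone}, the cone with apex at time $k$ contains the graph of $X$ and all the earlier cones. This gives the inclusion. If $\beta\ge0$, the length of $J_k$ is at most $(2A_*+|v|)k$. If $\beta<0$, each endpoint of $J_k$ is within $(2A_*+|v|)k$ of the corresponding endpoint of $J_0$. Integrating over $\beta$, $v$ and $\tau>\ell$ gives \eqref{increment}.
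\end{proof}

\begin{definition}
In the \emph{renewed state}, $V(0)$ is uniform on $[0,1]$, no particle is known, and $\cI=\cC_0$.
\end{definition}

\subsection{Attempts}

We now describe a procedure that waits for the renewed state to occur. For later use, we allow up to four of the initially known particles to be declared \emph{exceptional}. We fix $\delta\in(0,\delta_0]$, where $\delta_0\le1$ is a small constant. The procedure is \emph{interrupted} as soon as the total impulse received by the exceptional particles since time 0 reaches $\delta$. A reader interested only in the law of large numbers may assume that there are no exceptional particles.

Let $A$ be a large integer, which will be chosen in Lemma \ref{wait}. An integer time $k\ge1$ is \emph{good} if
\begin{itemize}
\item[(a)] $W_{k-j}+\dots+W_{k-1}\le Aj$ for $1\le j\le k$;
\item[(b)] the known nonexceptional particles alive at time $k$ all die before time $k+A$, and the sum of $1+v^2$ over them is at most $A$.
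\end{itemize}
An \emph{attempt} begins at a good time $k$ and ends at time $k^*=k+A+1$. We put $k'=k+A$.

Let $X^0$ be the motion that would follow time $k$ if all the unknown particles were deleted. Before interruption, the work done on the body by the exceptional particles is at most $\delta$ times its maximal speed. By energy conservation, \eqref{mono}, (a) and (b), the speed of $X^0$ on $[k,k^*]$ before interruption is therefore bounded by a constant $A_1$, which depends on $A$. If $X^0$ is interrupted by time $k'+\frac14$, we declare that the attempt cannot succeed.

Otherwise we define a \emph{model path} for each
\[
\theta=(t_1,t_2,Y,U)\in[k'+\tfrac18,k'+\tfrac14]\times[k'+\tfrac12,k'+\tfrac34]\times[A_2,A_2+1]\times[0,1].
\]
It follows $X^0$ until time $t_1$. Its velocity jumps to $V_1$ at time $t_1$ and to $V_2$ at time $t_2$, and apart from these jumps it moves under the force $E$ alone after $t_1$. The values $V_1$ and $V_2$ are determined by
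\[
X(k^*)-X(t_1)=Y,\qquad V(k^*)=U.
\]
For fixed $t_1$ and $t_2$, this is an affine change of variables whose Jacobian is bounded above and below. We have $|V_2|\le C$ and $V_1\ge A_2-C$.

By \eqref{coll}, a jump from $V^-$ to $V^+$ is produced by a particle of velocity $V^-+\frac{M+1}2(V^+-V^-)$. We choose the constant $A_2$ so large that the first of the two particles has velocity greater than $A_1+1$, and both have relative speed at least 1. We let $A_*$ be a common bound for $A$, $A_1$ and the speeds of the model paths. We also choose $h\le\frac18$ with $E_0h/M\le\frac12$. If the two particles have lifetimes at most $h$, then each of them meets the model path just once, and both are dead at time $k^*$.

Consider the event that the unknown particles met by the model path during $[k,k^*]$ are exactly two such particles. It has a density $q(\theta)$ with respect to $d\theta$. Indeed, a particle with velocity $v$ and lifetime at most $h$ is met at the rate
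\[
|v-V|\,g(v)\,dv\int_0^h\tau\,\nu(d\tau),
\]
which is positive by A2. The probability of meeting no other unknown particle is bounded below by \eqref{window}. Hence $q(\theta)\ge q_0$ for a constant $q_0>0$.

The attempt \emph{succeeds} if the following three things happen in turn.
\begin{enumerate}
\item The body follows a model path in this way, and touches no exceptional particle during $(t_1,k^*]$.
\item An independent coin shows heads. Its probability of heads is
\[
\frac{q_0}{q(\theta)}\,e^{-\mu(\cC_{k^*}\cap\,\cI^*)},
\]
where $\cI^*$ is the inspected set at time $k^*$.
\item We inspect $\cC_{k^*}$ and find no new particle.
\end{enumerate}
The inspection is made only if (1) and (2) hold, and then \eqref{incone} holds at time $k^*$. The first attempt begins at the first good time not earlier than a prescribed time $k_0$. After a failure, the next attempt begins at the first good time not earlier than $k^*$.

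\begin{lemma}\label{attempt}
Condition on the past at the beginning of an attempt.

(i) With probability at least $c$, the attempt succeeds or the procedure is interrupted during it.

(ii) On the event of success, the density of $\theta$ is at most the constant $q_1=q_0e^{-\mu(\cC_0)}$. It equals $q_1$ if there are no exceptional particles.

(iii) Given success and $\theta$, the nonexceptional particles that are alive at or after time $k^*$ form a Poisson process on the complement of $\cC_{k^*}\cup\cI$, where $\cI$ is the set inspected at time 0.
\end{lemma}

\begin{proof}
Given (1), the probability of (2) and (3) is $q_1/q(\theta)$. So the density of success is $q_1$ if the model path avoids the exceptional particles after $t_1$, and is zero otherwise. This proves (ii).

After a success, no known nonexceptional particle is alive. By Lemma \ref{cone}, every living mark that has been inspected since time 0 lies in $\cC_{k^*}$. So (iii) follows from Lemma \ref{explore}.

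If $X^0$ is interrupted by time $k'+\frac14$, then with probability at least $c$ no unknown particle is met before that happens, and (i) holds. In the other case, suppose that the model path first meets an exceptional particle after $t_1$ on the leg that begins at time $t_j$. Let $w$ be the velocity of the particle and $D$ its signed distance from the body at time $t_j$. The square of the relative speed at the meeting is
\[
(V_j-w)^2+2ED/M.
\]
An impulse smaller than $\delta$ thus confines $V_j$ to a set of measure $O(\delta)$, when the earlier variables are given. Outside a set of $\theta$ of measure $O(\delta)$, either the procedure is interrupted with density at least $q_0$, or the attempt succeeds with density $q_1$. This proves (i) if $\delta_0$ is small.
\end{proof}

In particular, the number $N$ of attempts begun before success or interruption satisfies
\begin{equation}\label{geom}
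\PP(N>j)\le e^{-cj}.
\end{equation}

\begin{lemma}\label{wait}
The integer $A$ can be chosen so that the following holds. Let $0<\epsilon<1$ and $\ell=n^{1-\epsilon}$. Suppose that $H\le n$ and $k_0\le\ell$. Outside an event of probability $C_\epsilon e^{-cn^{\epsilon/2}}$, by time $n$ either an attempt has succeeded, or the procedure has been interrupted, or a nonexceptional particle with lifetime greater than $\ell$ is known.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. By \eqref{geom} we may assume that $N\le n^{\epsilon/2}$, and by Lemma \ref{speed} that $S_n\le\sum_{k<n}(1+W_k)\le Cn$. Now use \eqref{conc} with $\Gamma=1+\ell$ and $y=n^{\epsilon/2}$, together with \eqref{tails} and \eqref{window}. We may then also assume that the particles met by time $n$ satisfy
\begin{equation}\label{sums}
\sum_{A\le\tau\le\ell}(1+\tau)\le\frac{Cn}{A},\qquad\sum_{\tau\le\ell}(1+\tau)(1+v^2)\le Cn.
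\end{equation}
The constants $C$ in these bounds do not depend on $A$.

Suppose that none of the three alternatives occurs. Remove from $[1,n]$ the first $\ell+1$ and the last $A+1$ time units. Remove also an interval of length $A+2+\ell$ from the beginning of each attempt. This removes at most $n/2$ integers. At the remaining times, the only known nonexceptional particles that can be alive are those counted in \eqref{sums}. So (b) fails at no more than $Cn/A$ of these times. By the Hardy--Littlewood maximal inequality, the same is true of (a).

If $A$ is large enough, a good time remains. An attempt would have begun at that time, which is a contradiction.
\end{proof}

\subsection{The Length of a Cycle}

In this subsection there are no exceptional particles and $k_0=0$. Let $T$ be the time at which the first successful attempt ends.

\begin{lemma}\label{cycle}
From the renewed state, $\PP(T>n)\le C_\epsilon n^{-2+\epsilon}$ for every $\epsilon>0$. From the initial state of Section 1, with a given law of $V(0)$, we have $\PP(T>n)\to0$ uniformly in $|E|\le E_0$.

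In both cases the system at time $T$ is in the renewed state, and this state is independent of $(T,X(T))$. The conditional variance of $X(T)$ given $T$ is at least $1/12$.
\end{lemma}

\begin{proof}
Start from the renewed state, and let $\ell=n^{1-\epsilon}$. By Lemma \ref{explore}, \eqref{tails} and \eqref{increment}, the expected number of particles with $\tau>\ell$ that become known by time $T\wedge n$ is at most
\[
C\ell^{-2}\,\EE\big[S_{T\wedge n}+N\,(T\wedge n)\big].
\]
By \eqref{linear} and \eqref{geom}, this is at most $C\ell^{-2}(\log n)^2\,\EE(T\wedge n)$. So Lemma \ref{wait} yields
\[
\PP(T>n)\le C_\epsilon n^{-2+3\epsilon}\,\EE(T\wedge n).
\]
The trivial bound $T\wedge n\le n$ gives $\PP(T>n)\le C_\epsilon n^{-1+3\epsilon}$, whence $\EE(T\wedge n)\le C_\epsilon n^{3\epsilon}$. A second application gives $\PP(T>n)\le C_\epsilon n^{-2+6\epsilon}$. Since $\epsilon$ is arbitrary, the first assertion follows.

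For the initial state of Section 1 we replace \eqref{increment} by the bound $C/\ell$ of Lemma \ref{cone}. On the event $V(0)^2\le n$, the expected number above is then at most $C(n\ell^{-2}+\ell^{-1})$. This tends to zero if $\epsilon<\frac12$.

In both cases the living marks of $\cI$ lie in $\cC_T$. By Lemma \ref{attempt}, at the successful attempt $t_1$, $Y$ and $U$ are independent and uniform, and they are independent of the past at the beginning of that attempt. Given all of these, the gas seen from the body is Poisson on the complement of $\cC_T$. Since $X(T)=X^0(t_1)+Y$, the remaining assertions follow.
\end{proof}

We restart the procedure after each success. This divides the motion into an initial piece followed by \emph{cycles}. The pairs (duration, displacement) of the cycles are independent and identically distributed. With expectations taken from the renewed state, we define
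\[
u=\frac{\EE X(T)}{\EE T},\qquad\xi=X(T)-uT,\qquad Z=\sup_{s\le T}|X(s)-us|.
\]
By \eqref{linear} and Lemma \ref{cycle}, $|u|\le C$ and $\EE T^{3/2}+\EE Z^{3/2}\le C$.

At most $m$ cycles begin before time $m$. The maximum of the first $m$ partial sums of the centered variables $\xi$ has $L^{3/2}$ norm at most $Cm^{2/3}$, by the Burkholder inequality. The same bound holds for the largest of $m$ copies of $Z$. Therefore, from the renewed state,
\begin{equation}\label{weak}
\PP\Big(\sup_{s\le m}|X(s)-us|>m^{0.9}\Big)\le Cm^{-1/3}.
\end{equation}

\section{Particles with Long Lifetimes}

Lemma \ref{cycle} does not give $\EE Z^2<\infty$. A single particle with lifetime $t$ can postpone renewal for a time $t$, and in three dimensions such a particle appears in a cycle with probability of order $t^{-2}$. We shall show that the body keeps close to its mean velocity during such a delay. The reason is that the total impulse one particle can absorb is limited, while a collision with a very small impulse is unlikely.

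\begin{lemma}\label{block}
Let $m$ be a large integer and $\ell=m^{0.8}$. Consider a state with $H\le m^{0.9}$ in which all the known particles have lifetimes at most $\ell$, apart from at most four exceptional ones. With probability at least $1-Cm^{-1/3}$, either the exceptional particles receive a total impulse of at least $m^{-2}$ during $[0,m]$, or
\[
|X(m)-um|\le Cm^{0.9}.
\]
\end{lemma}

\begin{proof}
Run the procedure with $\delta=m^{-2}$, $k_0=\ell$ and $n=m^{0.9}$. As in Lemma \ref{cycle}, a new particle with $\tau>\ell$ becomes known before the procedure stops, and by time $n$, with probability at most $C(n\ell^{-2}+\ell^{-1})$. Interruption gives the first alternative. So by Lemma \ref{wait} we may assume that an attempt succeeds at a time $k^*\le n$. By Lemma \ref{speed} we may also assume that $|X(k^*)|\le Cn$.

At time $k^*$, remove the exceptional particles and fill $\cI\setminus\cC_{k^*}$ with an independent Poisson process of intensity $\mu$. Let $\tilde X(s)$ be the resulting displacement during $[k^*,k^*+s]$, and let $\tilde V$ be its derivative. The marks in $\cI$ were born before time 0 and $k^*>\ell$. So every added particle that is still alive has $\tau>\ell$.

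By Lemma \ref{attempt}, on the event that a given attempt succeeds, the joint law of $(t_1,Y,\tilde X)$ is at most a constant times a product law. Under this product law, $t_1$ and $Y$ are uniform and $\tilde X$ is the motion from the renewed state. Since $\EE N\le C$, it suffices to bound the following three events under the product law.

First, $\tilde X$ meets a particle with $\tau>\ell$ before time $m$. By \eqref{tails}, \eqref{window} and \eqref{linear}, this has probability at most $Cm\ell^{-2}$.

Second, $\sup_{s\le m}|\tilde X(s)-us|>m^{0.9}$. By \eqref{weak}, this has probability at most $Cm^{-1/3}$.

Third, the path $X(k^*)+\tilde X$ meets the line of an exceptional particle, at some $s\le m$, with a relative speed that would produce an impulse smaller than $\delta$. That line is determined by $X^0$ and $t_1$, because the particle is not touched during $(t_1,k^*]$. If $w$ is its velocity, then at the meeting
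\[
\tilde X(s)-ws=D-Y,\qquad|\tilde V(s)-w|\le C\delta,
\]
where $D$ does not depend on $Y$. The image of the set $\{s\le m:|\tilde V(s)-w|\le C\delta\}$ under the map $s\mapsto\tilde X(s)-ws$ has Lebesgue measure at most $C\delta m$. Since $Y$ is uniform and independent of $(t_1,\tilde X)$, the third event has probability at most $C/m$.

Outside these events the true motion follows $\tilde X$ until it first touches an exceptional particle. If that happens by time $m$, the first alternative holds. If it does not, the second holds.
\end{proof}

\begin{lemma}\label{strong}
Let $\kappa=1/2000$. From the renewed state,
\[
\PP\Big(\sup_{s\le t}|X(s)-us|>t^{1-\kappa}\Big)\le Ct^{-3}.
\]
Consequently there is $\eta>0$ such that $\EE Z^{2+\eta}\le C$.
\end{lemma}

\begin{proof}
Let $t$ be a large integer, and put $m=\lfloor t^{1/100}\rfloor$, $\ell=m^{0.8}$ and $a=m^{0.1}$. Divide $[0,t]$ into blocks of length $m$. We condition at the beginning of each block on the particles met so far, and on no other inspections. By Lemmas \ref{speed} and \ref{load}, we may assume that $S_t\le Ct$, and that $H_k\le a$ and $W_k^2\le Ca$ for all $k\le t$.

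Call a particle \emph{very long} if $\tau>t^{0.9}$. Apply \eqref{super} with $e^\psi=t^{0.8}$ on these particles and $\psi=0$ on the others. By \eqref{tails} and \eqref{window}, the integral is at most $C$ when $S_t\le Ct$. So outside an event of probability $Ct^{-4}$, at most four very long particles are met. In each block we declare to be exceptional those among them that are known and alive at its beginning. We now count three kinds of bad blocks.

In the first kind, a known particle with $\ell<\tau\le t^{0.9}$ is alive at the beginning. One such particle spoils at most $1+\tau/m$ blocks. By \eqref{tails}, \eqref{window} and \eqref{conc}, outside an event of probability $e^{-t^{0.04}}$ the number of these blocks is at most
\[
Ct\big(\ell^{-2}+(m\ell)^{-1}\big)+t^{0.95}\le Ctm^{-4/3}.
\]

In the second kind, the exceptional particles receive an impulse of at least $m^{-2}$. Each of them has $|v|\le\sqrt a$. Its velocity is monotone, and by \eqref{coll} it stays bounded by $C\sqrt a$. So it receives a total impulse of at most $C\sqrt a$ during $[0,t]$. There are at most $Cm^2\sqrt a$ blocks of this kind.

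In the third kind, the hypotheses of Lemma \ref{block} hold but its conclusion fails. For each block this has conditional probability at most $Cm^{-1/3}$. By Azuma's inequality, outside an event of probability $e^{-ct^{1/2}}$ there are at most $Ctm^{-4/3}$ such blocks.

A bad block or an incomplete block changes $X(s)-us$ by at most $Cm\sqrt a$. Any other block changes it by at most $Cm^{0.9}$. Hence
\[
\sup_{s\le t}|X(s)-us|\le Ctm^{-1/3}\sqrt a+Ctm^{-0.1}\le Ct^{1-2\kappa}.
\]
This proves the first assertion. Together with Lemma \ref{cycle}, it gives
\[
\PP(Z>t^{1-\kappa})\le\PP(T>t)+Ct^{-3}\le Ct^{-2+\kappa}.
\]
Since $(2-\kappa)/(1-\kappa)>2$, the moment bound follows.
\end{proof}

\section{Proof of the Asymptotic Behavior}

\begin{proof}[Proof of Theorem \ref{ThDrift}]
Let $T_i$, $\xi_i$ and $Z_i$ be the copies of $T$, $\xi$ and $Z$ belonging to the $i$th cycle. Let $n(t)$ be the number of cycles completed by time $t$. Then
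\begin{equation}\label{decomp}
\Big|X(t)-ut-\sum_{i\le n(t)}\xi_i\Big|\le Z_0+Z_{n(t)+1},
\end{equation}
where $Z_0$ is the supremum of $|X(s)-us|$ over the initial piece. It is finite by Lemma \ref{cycle}.

The pairs $(T_i,\xi_i)$ are independent and identically distributed, and $\EE\xi=0$. The $Z_i$ are identically distributed, and they have a finite moment of order $2+\eta$ by Lemma \ref{strong}. Thus almost surely
\[
\frac{n(t)}{t}\to\frac1{\EE T},\qquad\frac1{\sqrt n}\max_{i\le n}Z_i\to0.
\]
The strong law of large numbers gives $X(t)/t\to u$. Donsker's theorem and the time change $n(t)$ give the Brownian limit, with
\[
\sigma^2=\frac{\EE\xi^2}{\EE T}.
\]
By Lemma \ref{cycle}, $\EE\xi^2\ge1/12$. So $c\le\sigma\le C$. The law of $V(0)$ affects only the initial piece.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThEinstein}]
We take $V(0)$ to be gaussian as in Lemma \ref{reversal}. The bounds on $\EE T^{3/2}$, $\EE Z^{2+\eta}$ and $\EE\xi^2$ are uniform for $|E|\le E_0$. By Lemmas \ref{speed} and \ref{cycle}, the duration of the initial piece and the variable $Z_0$ are tight, again uniformly in $E$.

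Let $|E_j|\le E_0$ and $t_j\to\infty$. Under the force $E_j$, we have $n(t_j)\,\EE T/t_j\to1$ in probability. By \eqref{decomp}, Kolmogorov's maximal inequality and Lyapunov's central limit theorem,
\begin{equation}\label{uniform}
\frac{X(t_j)-u(E_j)t_j}{\sigma(E_j)\sqrt{t_j}}\quad\text{converges in law to a standard gaussian.}
\end{equation}
It follows that, as $t\to\infty$,
\[
\EE\arctan\frac{X(t)}t\to\arctan u(E),\qquad\Big|\EE e^{iX(t)/\sqrt t}\Big|\to e^{-\sigma(E)^2/2},
\]
uniformly for $|E|\le E_0$. The left sides are continuous in $E$ by Lemma \ref{exist}. Hence $u$ and $\sigma$ are continuous.

Reflection of the axis shows that $u(-E)=-u(E)$. For $E>0$, \eqref{rev} gives
\[
\PP\big(X(t)\le-\sqrt t\big)\le e^{-E\sqrt t}.
\]
If $u(E)\le0$, this would contradict Theorem \ref{ThDrift}, since $\sigma(E)>0$. So $u(E)$ has the sign of $E$.

Finally let $E_j\downarrow0$, and put $t_j=\max\{E_j,u(E_j)\}^{-2}$. Then $t_j\to\infty$, because $u$ is continuous and $u(0)=0$. Passing to a subsequence, we may assume that
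\[
u(E_j)\sqrt{t_j}\to p,\qquad E_j\sqrt{t_j}\to q,\qquad\max\{p,q\}=1.
\]
By \eqref{uniform}, $X(t_j)/\sqrt{t_j}$ converges in law to a gaussian with mean $p$ and variance $\sigma(0)^2$. Let $G$ be its density. Apply \eqref{rev} to continuous functions of $X(t_j)/\sqrt{t_j}$ with compact support. In the limit we get
\[
G(-x)=e^{-qx}G(x)\quad\text{for all }x.
\]
On the other hand, $G(-x)/G(x)=e^{-2px/\sigma(0)^2}$. Therefore $2p=q\,\sigma(0)^2$. In particular $q>0$, and
\[
\frac{u(E_j)}{E_j}\to\frac pq=\frac{\sigma(0)^2}2.
\]
Every sequence $E_j\downarrow0$ has such a subsequence, and $u$ is odd. This proves the Einstein relation.
\end{proof}

\end{document}
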